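\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{scho}[thm]{Scholium}
\newtheorem{defi}[thm]{Definition}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Cat}{\mathcal C}
\newcommand{\Hi}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\Dim}{\mathcal D}
\newcommand{\1}{\mathbf 1}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Proof}{\noindent{\em Proof}\,:\ }
\newcommand{\qed}{\hfill{\it Q.e.d.}\medskip}

\begin{document}

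\title{\bf Haar Weights and Heat Baths\\
Rapid Mixing of Non-Abelian Anyons in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a two-dimensional lattice of anyons, described by an arbitrary
unitary modular category and coupled to a local heat bath, thermalizes rapidly
at every positive temperature. The Davies semigroup satisfies a complete
modified logarithmic Sobolev inequality with a constant $ce^{-C\beta}$ that is
independent of the size of the lattice. Hence $n$ sites mix in time
$e^{O(\beta)}\log n$. The theorem covers Kitaev's quantum double model for every
finite group, its twisted versions, and the Levin--Wen model with tails for every
unitary fusion category, taken on the space where the branching rules hold.
The proof has a parallel in the Haar measure of a weak $C^*$-Hopf algebra. Two local
resamplings commute exactly if their overlap is weighted like the canonical
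grouplike element, and the Gibbs weight of a long block is nearly of this kind.
\end{abstract}

\tableofcontents

\section{Introduction}

The quantum double models of Kitaev \cite{Kit} and the string-net models of
Levin and Wen \cite{LW} store quantum information in their ground states. It has
long been expected \cite{DKLP} that in two dimensions this protection is lost in
contact with a heat bath. The usual mathematical model of such a bath is the
Davies semigroup \cite{Dav}. Alicki, Fannes and Horodecki \cite{AFH} showed that
for the toric code its spectral gap does not close as the system grows.
K\'om\'ar, Landon-Cardinal and Temme \cite{KLT} treated Abelian groups and found
a dependence on the inverse temperature of the Arrhenius form $e^{-C\beta}$.
Lucia, P\'erez-Garc\'{\i}a and P\'erez-Hern\'andez \cite{LPP} obtained a uniform
gap for all finite groups, with a much weaker dependence on $\beta$.

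A gap bounds the mixing time of $n$ sites only by a multiple of $n$. A modified
logarithmic Sobolev inequality, that is, exponential decay of the relative
entropy, brings this down to $\log n$. Stengele and coauthors \cite{St1,St2}
proved such inequalities for the toric code and for Abelian quantum doubles.
For general commuting projector codes the energy barrier is known to be bounded
\cite{LP}, but this alone does not bound the relaxation time. For string-nets the
equilibrium thermodynamics has been worked out \cite{RFSV}. To our knowledge the
following two dynamical problems have remained open.
\begin{description}
\item[I.] Do the non-Abelian quantum doubles satisfy a modified logarithmic
Sobolev inequality uniformly in the system size? Can the constant be taken of
Arrhenius form?
\item[II.] Does such an inequality, or at least a uniform gap, hold for
string-net models whose anyons have non-integral dimensions?
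\end{description}
We answer both affirmatively. For any unitary modular category, on a closed
surface of any genus, the Gibbs state $\rho$ and the Davies generator $L$ satisfy
\[
D(e^{tL}\sigma\|\rho)\le e^{-\alpha t}D(\sigma\|\rho),\qquad
\alpha=c\,e^{-C\beta},
\]
with $c,C>0$ independent of the lattice size and of $\beta$
(Theorem \ref{main}). In Problem II the branching rules are imposed on the Hilbert
space, as in \cite{RFSV}. The variant in which they are enforced only by a finite
energy penalty is not treated here. In Problem I there is no constraint.

The idea has a parallel in the integral theory of B\"ohm, Nill and Szlach\'anyi
\cite{BNS}. In a finite group the regular representation contains each
irreducible $z$ exactly $d_z$ times, which makes averaging exact. No object has
this property when the $d_z$ are irrational. In a weak $C^*$-Hopf algebra the
multiplicities are replaced by the block traces of a positive element, the
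canonical grouplike element, and averaging with the Haar measure is exact again.
We let the Boltzmann factor play the part of this element. On a block of $b$ sites
its block traces are proportional to the $d_z$ up to a factor $1+O(e^\beta/b)$,
and this factor is all that is lost when the entropy is split along the block.

Section 2 sets up an entropy calculus for weighted subalgebras. It uses the
change of measure of Junge, LaRacuente and Rouz\'e \cite{JLR} and two results of
Gao and Rouz\'e \cite{GR}.

Section 3 introduces Haar weights and proves a factorization of the entropy for
open chains of anyons. The averaging over overlaps is a classical device
\cite{BCC,Ces}, and so is the comparison of distant moves with paths of local
ones \cite{DS}. Approximate factorization over a large overlap also underlies
\cite{LPP}, where it is proved for boundary states of a tensor network.

In Section 4 we thread a chain through all sites of the surface, in the spirit of
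\cite{AFH}, add the handles, and deduce the theorem on the Davies semigroup. The
Appendix identifies the models of Kitaev and of Levin and Wen as special cases.

\section{The Entropy Calculus}

All Hilbert spaces are finite dimensional, representations are unital
$^*$-re\-pre\-sen\-ta\-tions, and $\tr$ is the ordinary trace. A channel is a
completely positive trace preserving map. We write $\Phi\le\Psi$ if $\Psi-\Phi$
is completely positive. For positive operators put
\[
D(\sigma\|\tau)=\tr\sigma(\log\sigma-\log\tau)-\tr\sigma+\tr\tau .
\]
This function is non-negative, homogeneous, additive on direct sums and convex
in $\tau$, and it does not increase under channels. In proofs we take $\sigma$
invertible. The general case follows by continuity.

\subsection{Weighted algebras}

\begin{defi}
A {\em weight} on a $C^*$-algebra $\A=\bigoplus_xB(V_x)$ is a positive invertible
element $w=\bigoplus_xw_x$. Let $t_x=\tr w_x$ and let $e^x_{ij}$ be matrix units.
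In any representation of $\A$ we define
\begin{equation}\label{Pi}
\Pi_{\A,w}(\sigma)=\sum_x\frac1{t_x}\sum_{i,j}
w^{1/2}e^x_{ij}\,\sigma\,e^x_{ji}w^{1/2},\qquad
\Ent_{\A,w}(\sigma)=D(\sigma\|\Pi_{\A,w}\sigma).
\end{equation}
We call $(\A,w)$ a {\em part} of $(\M,v)$ if $\A$ is a unital subalgebra of $\M$
and $v=ww'$, where $w'\in\M$ is positive and commutes with $\A$.
\end{defi}

On $\bigoplus_xV_x\ot K_x$ the channel $\Pi_{\A,w}$ removes the off-diagonal
blocks and replaces the state of $V_x$ by $w_x/t_x$. It is therefore a resampling
of $\A$. Its dual is a conditional expectation onto the commutant $\A'$, and it
projects the positive operators onto the cone
${\cal P}(\A,w)=\{wy\mid 0\le y\in\A'\}$. We omit $w$ when it is clear.

\begin{lem}\label{calc}
In every representation the following hold.
\begin{description}
\item[i)] $\Ent_\A(\sigma)=\min\{D(\sigma\|\tau)\mid\tau\in{\cal P}(\A,w)\}$,
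and for positive $\omega$
\begin{equation}\label{tri}
D(\sigma\|\Pi_\A\omega)\le\Ent_\A(\sigma)+D(\sigma\|\omega).
\end{equation}
\item[ii)] If $k\in\A$ is invertible then
$\Ent_{\A,kwk^*}(k\sigma k^*)\le\|k\|^2\Ent_{\A,w}(\sigma)$.
\item[iii)] If $\A$ is a part of $\M$ then $\Ent_\A\le\Ent_\M$ and
$\Pi_\A\Pi_\M=\Pi_\M\Pi_\A=\Pi_\M$.
\end{description}
\end{lem}
\Proof {\bf i)} For invertible $\tau$ in the cone, $\log\Pi_\A\sigma-\log\tau$
lies in $\A'$. On $\A'$ the functionals $\sigma$ and $\Pi_\A\sigma$ agree. Hence
\[
D(\sigma\|\tau)=D(\sigma\|\Pi_\A\sigma)+D(\Pi_\A\sigma\|\tau).
\]
This gives the first claim. For the second take $\tau=\Pi_\A\omega$.

{\bf ii)} By homogeneity we may assume $\|k\|=1$. With $l=(1-k^*k)^{1/2}$ the map
$\sigma\mapsto k\sigma k^*\oplus l\sigma l$ is a channel, so
$D(k\sigma k^*\|k\tau k^*)\le D(\sigma\|\tau)$. Moreover
$k{\cal P}(\A,w)k^*={\cal P}(\A,kwk^*)$. Now apply i).

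{\bf iii)} We have ${\cal P}(\M,v)\subset{\cal P}(\A,w)$ and $\M'\subset\A'$. \qed

\subsection{From variance to entropy}

We quote two results. The first is from \cite[Section 5]{GR}, in the form of
\cite[Lemma 2.3]{GJLL}. The second is \cite[Theorem 3.3]{GR}.

\begin{thm}\label{quoted}
Let $\Pi$ be a channel of the form (\ref{Pi}).
\begin{description}
\item[a)] If a channel $\Psi$ satisfies $\Psi\Pi=\Pi\Psi=\Pi$ and
$0.9\,\Pi\le\Psi\le1.1\,\Pi$, then
$D(\sigma\|\Pi\sigma)\le2D(\sigma\|\Psi\sigma)$.
\item[b)] Let $e^{tL}$ be a semigroup of channels converging to $\Pi$. Suppose
its dual is symmetric, with spectral gap $\lambda$, for the inner product
$\tr(vx^*y)$ of a faithful invariant state $v$. If ${\rm id}\le a\,\Pi$ then
\[
-\tr L(\sigma)(\log\sigma-\log\Pi\sigma)\ge\frac\lambda a\,D(\sigma\|\Pi\sigma),
\]
and this remains true after tensoring with the identity of any ancilla.
\end{description}
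\end{thm}

Let $(\M,v)$ be a weighted algebra with $\M=\bigoplus_xB(V_x)$. Put
$\Hi_0=\bigoplus_xV_x$, $M=\dim\Hi_0$ and $\chi=\|v\|\,\|v^{-1}\|$. On $B(\Hi_0)$
we use the norm $\|x\|_v^2=\tr(vx^*x)$. For $\A\subset\M$ let $\Var_\A(x)$ be the
squared distance of $x$ from $\A'$. If $\A$ is a part of $\M$, then $\Pi_\A v=v$.
In that case the dual $E_\A$ of $\Pi_\A$ is the orthogonal projection onto $\A'$.

\begin{prop}\label{varent}
Let $\A_1,\dots,\A_m$ be parts of $\M$, and let
$\Var_\M\le P\sum_j\Var_{\A_j}$ on $B(\Hi_0)$ with $P\ge1$. Then in every
representation of $\M$
\[
\Ent_\M\le4P\log(10M^2\chi^2)\sum_j\Ent_{\A_j}.
\]
\end{prop}
\Proof Put $\ell=\log(10M^2\chi^2)$, $k=\lceil mP\ell\rceil$ and
$\Psi=(\frac1m\sum_j\Pi_{\A_j})^k$. By (\ref{tri}), convexity and induction on the
exponent,
\[
D(\sigma\|\Psi\sigma)\le\frac km\sum_j\Ent_{\A_j}(\sigma)
\le2P\ell\sum_j\Ent_{\A_j}(\sigma).
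\]
By Theorem \ref{quoted}.a) it remains to show $0.9\,\Pi_\M\le\Psi\le1.1\,\Pi_\M$.

Choose matrix units of $\M$ that diagonalize $v$. Both channels have the form
$\sigma\mapsto\sum_{a,b}c_{ab}\,a\sigma b^*$, where $a,b$ run over these matrix
units and the Hermitian matrix $c$ does not depend on the representation. For
$\Pi_\M$ this matrix is diagonal, with entries at least $1/(M\chi)$.

On $B(\Hi_0)$ the hypothesis gives
$\|(\frac1m\sum_jE_{\A_j})^k-E_\M\|\le(1-\frac1{mP})^k\le e^{-\ell}$. Passing from
$\|\cdot\|_v$ to the Hilbert--Schmidt norm costs a factor $\chi^{1/2}$. The maps
$\sigma\mapsto a\sigma b^*$ are orthonormal as operators on the
$M^2$-dimensional space $B(\Hi_0)$. So the coefficient matrix of $\Psi-\Pi_\M$
has norm at most $M\chi^{1/2}e^{-\ell}\le0.1/(M\chi)$. The two inequalities
therefore hold for the coefficient matrices, and hence in every
representation. \qed

\section{Haar Weights and Fusion Chains}

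In this Section $\Cat$ is a unitary fusion category with simple objects $z$,
dimensions $d_z\ge1$ and fusion coefficients $N_{ab}^z$. We put
$\Dim=\sum_zd_z^2$. For an object $U$ we have $\End(U)=\bigoplus_zB(\Hom(z,U))$,
with the standard trace $\Tr a=\sum_zd_z\tr a_z$. Morphism spaces carry the inner
product $\Tr(a^*b)$. Bending a leg with a standard solution of the conjugate
equations is unitary for this inner product.

A weighted object is an object $U$ with a weight $w_U$ on $\End(U)$. Its block
traces are denoted by $t_z(U)$, and we write $\Pi_U$ and $\Ent_U$. A tensor
product $UV$ carries the product weight, so that
\begin{equation}\label{fus}
t_z(UV)=\sum_{a,b}N_{ab}^z\,t_a(U)\,t_b(V).
\end{equation}

\subsection{Haar weights}

\begin{defi}
Let $\Omega$ be a weighted object containing every simple object. Its
{\em distortion} is
\[
K(\Omega)=\max_z\frac{t_z(\Omega)}{d_z}\Big/\min_z\frac{t_z(\Omega)}{d_z}.
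\]
The weight is called a {\em Haar weight} if $K(\Omega)=1$.
\end{defi}

The next remark explains the name. It is not needed in the proofs.

\begin{scho}
Let $A=\bigoplus_zB(V_z)$ be a pure weak $C^*$-Hopf algebra with representation
category $\Cat$, Haar measure $h_A$ and canonical grouplike element $g_A$.
Identify $A$ with $\End(\bigoplus_zz\ot V_z)$. The block traces of $g_A^{-1}$ are
proportional to the $d_z$ \cite{BS}, so $g_A^{-1}$ is a Haar weight. By the formula
for $\Delta(h_A)$ in \cite[Lemma 4.6]{BNS}, the channel $\Pi_{A,g_A^{-1}}$ is
$\sigma\mapsto h_{A(2)}\,\sigma\,S(h_{A(1)})$.
\end{scho}

\begin{prop}\label{haar}
Let $X,\Omega,Y$ be weighted objects, the weight of $\Omega$ being Haar. Then in
every representation of $\End(X\Omega Y)$
\[
\Pi_{X\Omega}\,\Pi_{\Omega Y}=\Pi_{X\Omega Y}.
\]
\end{prop}
\Proof Normalize so that $t_z(\Omega)=d_z$ and $\Tr w_X=\Tr w_Y=1$. By
(\ref{fus}) we get $t_z(U)=d_z$ for $U=X\Omega$, $\Omega Y$ and $X\Omega Y$. Put
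$\Phi_U(\sigma)=\sum_uu\sigma u^*$, where $u$ runs over an orthonormal basis of
$\End(U)$. This does not depend on the basis. With the basis
$d_z^{-1/2}e^z_{ij}$ we see that $\Phi_U(\sigma)$ commutes with $\End(U)$, and that
$\Pi_U=w_U\Phi_U$ for these three objects. Since $w_Y$ commutes with
$\End(X\Omega)$,
\begin{equation}\label{prod}
\Pi_{X\Omega}\Pi_{\Omega Y}(\sigma)=w_{X\Omega Y}\sum_{u,v}
(uw_\Omega^{1/2}v)\,\sigma\,(uw_\Omega^{1/2}v)^*,
\end{equation}
with $u$ and $v$ running over orthonormal bases of $\End(X\Omega)$ and
$\End(\Omega Y)$.

Decompose $\Omega$ by isometries $\iota_{zi}\colon z\to\Omega$ with
$w_\Omega\iota_{zi}=\lambda_{zi}\iota_{zi}$. Thus $\sum_i\lambda_{zi}=d_z$. Take
$u=f(1\ot\iota_{zi}^*)$ and $v=(\iota_{z'j}\ot1)q$, where $f$ and $q$ run over
orthonormal bases of $\Hom(Xz,X\Omega)$ and $\Hom(\Omega Y,z'Y)$. Then
\[
uw_\Omega^{1/2}v=\delta_{zz'}\delta_{ij}\,\lambda_{zi}^{1/2}\,a_{fq},\qquad
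a_{fq}=(f\ot1_Y)(1_X\ot q).
\]
So the sum in (\ref{prod}) equals $\sum_zd_z\sum_{f,q}a_{fq}\sigma a_{fq}^*$.

We claim that the $d_z^{1/2}a_{fq}$ form an orthonormal basis of
$\End(X\Omega Y)$. Bend the incoming leg $X$ and the outgoing leg $Y$. This
identifies $\End(X\Omega Y)$ with $\Hom(\Omega Y\bar Y,\bar XX\Omega)$. It turns
$a_{fq}$ into a composite $f'q'$, where $f'$ and $q'$ run over orthonormal bases
of $\Hom(z,\bar XX\Omega)$ and $\Hom(\Omega Y\bar Y,z)$. By semisimplicity these
composites are an orthogonal basis. Since $f'^*f'=d_z^{-1}1_z$, they have squared
norm $d_z^{-1}$. This proves the claim. Hence (\ref{prod}) is
$w_{X\Omega Y}\Phi_{X\Omega Y}(\sigma)=\Pi_{X\Omega Y}(\sigma)$. \qed

\begin{coro}\label{overlap}
If $\Omega$ contains every simple object then, for arbitrary weights and in every
representation,
\[
\Ent_{X\Omega Y}\le K(\Omega)\,(\Ent_{X\Omega}+\Ent_{\Omega Y}).
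\]
\end{coro}
\Proof For a Haar weight use Proposition \ref{haar} and (\ref{tri}) with
$\omega=\Pi_{\Omega Y}\sigma$. In general let $k$ be the central element of
$\End(\Omega)$ which equals $(d_z/t_z(\Omega))^{1/2}$ on the block $z$. Then
$kw_\Omega k$ is a Haar weight. We mark the corresponding entropies by a prime.
As $k$ belongs to all three algebras, Lemma \ref{calc}.ii) gives
\begin{align*}
\Ent_{X\Omega Y}(\sigma)&\le\|k^{-1}\|^2\Ent'_{X\Omega Y}(k\sigma k)
\le\|k^{-1}\|^2(\Ent'_{X\Omega}+\Ent'_{\Omega Y})(k\sigma k)\\
&\le\|k^{-1}\|^2\|k\|^2(\Ent_{X\Omega}+\Ent_{\Omega Y})(\sigma).
\end{align*}
Finally $\|k^{-1}\|^2\|k\|^2=K(\Omega)$. \qed

\subsection{Gibbs weights}

Fix an object $R$ containing every simple object, and a {\em site Hamiltonian}
$h\in\End(R)$ with $0\le h\le1$. The bounds on $h$ only fix the unit of energy.
For $\beta\ge0$ we give $R$ the weight $e^{-\beta h}$, and we set
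\[
\kappa=\Dim\,d_R\,e^\beta\ \ge1 .
\]
In the rest of this Section $C$ denotes constants depending only on $\Cat$ and $R$.

\begin{lem}\label{PF}
$K(R^{\ot b})\le1+\kappa/b$ for all $b\ge1$.
\end{lem}
\Proof In the fusion algebra consider
\[
t=\frac1{\Tr e^{-\beta h}}\sum_zt_z(R)\,z,\qquad \pi=\frac1\Dim\sum_zd_z\,z .
\]
Both have dimension 1, and $a\pi=\pi a=\pi$ for every $a$ of dimension 1. All
coefficients of $t$ are at least $\epsilon=e^{-\beta}/d_R$, and those of $\pi$ are
at most 1. So $t=\epsilon\pi+(1-\epsilon)s$, where $s$ has non-negative
coefficients and dimension 1. It follows that
\[
t^b=(1-q)\pi+q\,s^b,\qquad q=(1-\epsilon)^b .
\]
The coefficient of $z$ in $s^b$ lies in $[0,1/d_z]$. Thus the ratio of the
coefficients of $z$ in $t^b$ and in $\pi$ lies between $1-q$ and $1-q+q\Dim$.
By (\ref{fus}),
$K(R^{\ot b})\le1+\Dim q/(1-q)\le1+\Dim/(b\epsilon)$. \qed

\subsection{Short chains}

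From now on $\Cat$ has a unitary braiding. For an interval $I\subset[1,N]$ let
$\A_I\subset\End(R^{\ot N})$ be the algebra of the tensor factors in $I$. We use
the subscript $I$ for the associated channels, entropies and variances. Iterating
Corollary \ref{overlap} on small scales would lose a factor $\kappa$ at every
step. The next Lemma pays this factor only once.

\begin{lem}\label{short}
For $N\ge2$, in every representation of $\End(R^{\ot N})$,
\[
\Ent_{[1,N]}\le C(1+\beta)e^\beta N^3\sum_{j=1}^{N-1}\Ent_{[j,j+1]}.
\]
\end{lem}
\Proof We verify the hypothesis of Proposition \ref{varent}. Let $v$ be the product
weight. Let $v'$ arise from $v$ by making the weight of site 1 Haar, as in the
proof of Corollary \ref{overlap}. Then $c_1v\le v'\le c_2v$ with
$c_2/c_1=K(R)\le1+\kappa$. Primes refer to $v'$.

Let $u_j\in\A_{[j,j+1]}$ be the braiding. For $2\le i\le N$ put
$b_i=u_1\cdots u_{i-1}$ and $\B_i=b_i^*\A_{[1,2]}b_i$. By naturality, conjugation
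by $b_i$ moves site $i$ to position 1 and shifts the sites $1,\dots,i-1$ one step
to the right. In particular $b_iv'b_i^*$ has the Haar weight at position 2. Apply
Proposition \ref{haar} with $\Omega$ at that position, and conjugate back:
\[
\Pi'_{\B_i}\Pi'_{[1,i-1]}=\Pi'_{[1,i]}.
\]
The duals of these three channels are orthogonal projections for
$\|\cdot\|_{v'}$. The first two therefore commute, and
$\Var'_{[1,i]}\le\Var'_{[1,i-1]}+\Var'_{\B_i}$. Since $\B_2=\A_{[1,2]}$, we get
$\Var'_{[1,N]}\le\sum_{i\ge2}\Var'_{\B_i}$. Each variance is a minimum of squared
norms, so returning to $v$ gives
\[
\Var_{[1,N]}\le(1+\kappa)\sum_{i=2}^N\Var_{\B_i}.
\]

All sites have the same weight in $v$. Hence $u_j$ commutes with $v$, and
conjugation by $u_j$ is an isometry for $\|\cdot\|_v$. It fixes $\A_{[j,j+1]}'$,
so $\|u_jxu_j^*-x\|_v\le2\Var_{[j,j+1]}(x)^{1/2}$. By telescoping,
\[
\Var_{\B_i}(x)^{1/2}=\Var_{[1,2]}(b_ixb_i^*)^{1/2}
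\le\Var_{[1,2]}(x)^{1/2}+\|b_ixb_i^*-x\|_v
\le3\sum_j\Var_{[j,j+1]}(x)^{1/2}.
\]
By the Cauchy--Schwarz inequality we may take $P=9(1+\kappa)N^2$. Finally
$M\le d_R^N$ and $\chi\le e^{\beta N}$. \qed

\subsection{Long chains}

\begin{thm}\label{chain}
For all $N\ge2$ and $\beta\ge0$, in every representation of $\End(R^{\ot N})$,
\[
\Ent_{[1,N]}\le C(1+\beta)e^{7\beta}\sum_{j=1}^{N-1}\Ent_{[j,j+1]}.
\]
\end{thm}
\Proof Let $c(N)$ be the best constant in this inequality that is valid for all
chains of at most $N$ sites and all representations. Let $N\ge8$ and
$N<m\le3N/2$, and put $b=\lfloor\sqrt{N/2}\rfloor$. The interval $[m-N+1,N]$ has
at least $N/2$ sites. So it contains $b$ disjoint intervals $J_1,\dots,J_b$ of $b$
sites each. The intervals $[1,\max J_l]$ and $[\min J_l,m]$ have at most $N$ sites,
and their overlap is $J_l$. By Corollary \ref{overlap} and Lemma \ref{PF},
\[
\Ent_{[1,m]}\le\Big(1+\frac\kappa b\Big)c(N)
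\Big(\sum_{j<m}\Ent_{[j,j+1]}+\sum_{[j,j+1]\subset J_l}\Ent_{[j,j+1]}\Big).
\]
Averaging over $l$ we obtain
\[
c(\lfloor3N/2\rfloor)\le\Big(1+\frac\kappa b\Big)\Big(1+\frac1b\Big)c(N)
\le e^{2\kappa/b}c(N).
\]
Start from $N_0=\lceil8\kappa^2\rceil$ and put
$N_{k+1}=\lfloor3N_k/2\rfloor\ge\frac43N_k$. At step $k$ we have
$b\ge\kappa(4/3)^{k/2}$. Since $2\sum_{k\ge0}(3/4)^{k/2}<15$, it follows that
$\sup_Nc(N)\le e^{15}c(N_0)$. Lemma \ref{short} gives
$c(N_0)\le C(1+\beta)e^{7\beta}$. \qed

\section{Anyons on a Closed Surface}

We now assume that $\Cat$ is modular. The chain of Section 3 will account for all
degrees of freedom except the topological ones. These will be treated as one
additional site, whose size does not depend on the lattice.

\subsection{The model}

\begin{defi}
A {\em lattice} on a closed connected oriented surface $\Sigma$ of genus $g$ is an
embedded graph with $n\ge2$ vertices, called sites. It is required to contain a
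simple path through all sites, and $2g$ further edges $e_1,\dots,e_{2g}$ with $4g$
distinct endpoints, such that the complement of the path and these edges is an
open disk.
\end{defi}

The square and triangular lattices on an $l\times l$ torus, $l\ge3$, are examples.
Take a path running back and forth along the rows, together with one horizontal and
one vertical edge that wrap around the torus.

Label every site by $R$. Let $\Hi$ be the Hilbert space assigned to the labelled
surface by the unitary Reshetikhin--Turaev theory of $\Cat$. We use the following
standard properties of this theory \cite[Chapter IV]{Tur}, \cite{BK}.
\begin{description}
\item[Z1.] A disk $\Delta$ with $k$ sites in its interior and none on its boundary
carries a representation of $\End(R^{\ot k})$ on $\Hi$. Its image $\A_\Delta$ depends
only on the isotopy class of $\Delta$ relative to the sites. Subdisks around
consecutive sites correspond to tensor factors, and disjoint disks give commuting
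algebras.
\item[Z2.] A disk containing all sites gives an identification
$\Hi=\Hom(\1,F\ot R^{\ot n})$, where $F=(\bigoplus_zz\ot\bar z)^{\ot g}$. Let
$\Sigma_0$ be the complement of a subdisk around the last $n-k$ sites. A ribbon graph
in $\Sigma_0\times[0,1]$ with ends $R$ at the first $k$ sites defines an element of
$\End(F\ot R^{\ot k})$. Graphs over a disk give the algebra of that disk.
\item[Z3.] The state spaces are spanned by ribbon graphs in a handlebody. Surgery
along a framed link may be replaced, up to a non-zero scalar, by colouring the link
with $\sum_zd_zz$.
\end{description}
By Z1 each site $s$ carries a copy $h_s$ of $h$. The Hamiltonian and the Gibbs state are
\[
H=\sum_sh_s,\qquad\rho=e^{-\beta H}/\tr e^{-\beta H}.
\]
The algebra of a disk is weighted by the product of the $e^{-\beta h_s}$ over the
sites in it. For an edge $e$, the symbols $\A_e$ and $\Ent_e$ refer to a thin disk
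around $e$. Constants may now depend on $g$ as well.

\subsection{The handles}

Let $g\ge1$. Let $\Delta$ be a thin disk around the path, and let $S$ be the set of
endpoints of the $e_j$. These edges meet $\Delta$ in $4g$ disjoint slits, which do not
disconnect it. We can therefore cut $\Delta$ along an arc into two disks. The first,
$\Delta_0$, contains $S$ and the slits. The second contains all other sites.

Let $\Sigma_0$ be the union of $\Delta_0$ with thin bands around the $e_j$. Its
complement is a disk, isotopic to the second one. Ordering the sites of $S$ first, we
are in the situation of Z2 with $k=4g$. Put $\M=\End(F\ot R^{\ot4g})$.

\begin{lem}\label{gen}
$\M$ is generated by $\A_{\Delta_0}$ and $\A_{e_1},\dots,\A_{e_{2g}}$.
\end{lem}
\Proof We first show that ribbon graphs in $\Sigma_0\times[0,1]$ span $\M$. The
algebra $\M$ is spanned by the elements $ab^*$ with $a,b\in\Hom(z,F\ot R^{\ot4g})$
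and $z$ simple. By Z3 we may represent $a$ and $b$ by graphs in handlebodies, each with
a leg $z$ ending in the disk $\Sigma\setminus\Sigma_0$. Glue the first handlebody to the
mirror image of the second along this disk. The result has the boundary of
$\Sigma_0\times[0,1]$, and it represents a non-zero multiple of $ab^*$. By the
Lickorish--Wallace theorem it arises from $\Sigma_0\times[0,1]$ by surgery. By Z3 it is
a linear combination of ribbon graphs.

Now take any such graph. After an isotopy it lies over $\Delta_0$, except for finitely
many strands which cross a band, at distinct heights. We may assume that such a strand
has a simple label $x$ and runs along $e_j$ from one endpoint to the other. During the
crossing we keep all other strands at a third site of $S$. There we decompose their
tensor product into simple objects $y$. The remaining sites are labelled by $\1$.

Since $x$, $y$ and $\1$ are summands of $R$, the configurations just before and after the
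crossing are summands of $R^{\ot4g}$. The crossing itself is given by an element of
$\A_{e_j}$ which carries $x\ot\1\subset R\ot R$ to $\1\ot x\subset R\ot R$. The pieces of
the graph between crossings give elements of $\A_{\Delta_0}$. So the graph is a sum of
products of such elements. \qed

\begin{thm}\label{fact}
Let $\K$ be any ancilla, and let $\sigma$ be a state on $\Hi\ot\K$ with marginal
$\sigma_\K$. Then
\[
D(\sigma\|\rho\ot\sigma_\K)\le Ce^{(9+4g)\beta}\sum_e\Ent_e(\sigma),
\]
where $C$ depends only on $\Cat$, $R$ and $g$.
\end{thm}
\Proof Give $F$ the weight 1. The algebra $\End(F\ot R^{\ot n})$ acts irreducibly on
$\Hi$, and its weight acts as $e^{-\beta H}$. So the left hand side is the entropy of
this algebra. For $g=0$ the assertion is Theorem \ref{chain}.

For $g\ge1$ apply Corollary \ref{overlap} with $X=F$ and $\Omega=R^{\ot4g}$, taking the
remaining sites for $Y$. By Lemma \ref{PF},
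\[
D(\sigma\|\rho\ot\sigma_\K)\le(1+\kappa)(\Ent_\M+\Ent_\Delta)(\sigma).
\]
By Lemma \ref{gen} and finite dimensionality there is a $P_0\ge1$ such that
\[
\Var_\M\le P_0\Big(\Var_{\Delta_0}+\sum_j\Var_{e_j}\Big)
\]
for the weight 1. The configuration $(\Sigma_0,\Delta_0,S,e_j)$ is determined up to
diffeomorphism by the cyclic order and the pairing of the slits. So there are only
finitely many cases, and $P_0$ can be chosen independently of the lattice.

The weight of $\M$ lies between $e^{-4g\beta}$ and 1. For this weight the same
inequality therefore holds with $P_0e^{4g\beta}$. Proposition \ref{varent} gives
\[
\Ent_\M\le C(1+\beta)e^{4g\beta}\Big(\Ent_{\Delta_0}+\sum_j\Ent_{e_j}\Big).
\]
Now $\Ent_{\Delta_0}\le\Ent_\Delta$ by Lemma \ref{calc}.iii), and $\Ent_\Delta$ is bounded
by Theorem \ref{chain}. The total factor is at most $C(1+\beta)^2e^{(8+4g)\beta}$. \qed

\subsection{The Davies semigroup}

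A bath is given by self-adjoint couplings $S_j$ and by positive rates satisfying
$\gamma_j(-\omega)=e^{-\beta\omega}\gamma_j(\omega)$. Write $S_j=\sum_\omega S_j(\omega)$
with $[H,S_j(\omega)]=-\omega S_j(\omega)$. The Davies generator is $L=\sum_jL_j$, where
\[
L_j(\sigma)=\sum_\omega\gamma_j(\omega)\Big(S_j(\omega)\sigma S_j(\omega)^*
-\tfrac12\{S_j(\omega)^*S_j(\omega),\sigma\}\Big).
\]
The dual of each $L_j$ is symmetric for $\tr(\rho x^*y)$. The entropy production
$\EP_j(\sigma)=-\tr L_j(\sigma)(\log\sigma-\log\rho)$ is non-negative. We omit the
Hamiltonian part of the evolution, since it commutes with $L$ and preserves the relative
entropy to $\rho$.

\begin{defi}\label{bath}
The bath is {\em local of range $r$} if for every edge $e$ there are a disk
$\Delta_e\supset e$ with at most $r$ sites and a set $J_e$ of couplings, such that
\begin{description}
\item[i)] the $S_j$, $j\in J_e$, belong to the algebra $\End(R^{\ot k})$ of $\Delta_e$
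and generate a subalgebra containing $\A_e$;
\item[ii)] up to isomorphism, these local data are taken from a fixed finite list,
and no coupling belongs to more than $r$ of the sets $J_e$;
\item[iii)] $\gamma_j(\omega)\ge\gamma_0e^{-r\beta}$ for $j\in J_e$ and
$|\omega|\le r$, where $\gamma_0>0$.
\end{description}
\end{defi}
Condition i) says that the bath acts on all local degrees of freedom. Condition ii) holds
for periodic models. Condition iii) holds, for example, for the Metropolis rates
$\min(1,e^{\beta\omega})$. Below, $c>0$ depends only on $\Cat$, $R$, $h$, $g$, $r$ and the
list in ii).

\begin{lem}\label{local}
For a local bath and any ancilla,
$\sum_{j\in J_e}\EP_j\ge c\gamma_0e^{-3r\beta}\Ent_e$.
\end{lem}
\Proof We first work on the space $\Hi_0$ of the algebra of $\Delta_e$. Its weight $v$
satisfies $e^{-r\beta}\le v\le1$. Since $H$ is a sum of one-site terms, the $S_j(\omega)$
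belong to this algebra, and only frequencies $|\omega|\le r$ occur. For $j\in J_e$ they
generate a $^*$-algebra $\N\supset\A_e$. The Dirichlet form of $L_e=\sum_{j\in J_e}L_j$ is
\[
\tfrac12\sum_{j\in J_e}\sum_\omega\gamma_j(\omega)\,\|[S_j(\omega),x]\|_v^2 ,
\]
and its kernel is $\N'$. With all rates and the weight replaced by 1, the form has a
positive gap which does not depend on $\beta$. Hence $L_e$ has a gap
$\lambda\ge c\gamma_0e^{-2r\beta}$.

The limit $\Pi$ of $e^{tL_e}$ has the form (\ref{Pi}) for $\N$ and some weight $u$, and it
fixes $v$. So in each block of $u$ the ratio of the eigenvalues is at most $e^{r\beta}$. The
Cauchy--Schwarz inequality, applied to the coefficient matrices as in Proposition
\ref{varent}, gives ${\rm id}\le a\Pi$ with
\[
a=\sum_x\tr u_x\,\tr u_x^{-1}\le(\dim\Hi_0)^2e^{r\beta}.
\]

The space $\Hi\ot\K$ is a subrepresentation of a multiple of $\Hi_0$. So Theorem
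\ref{quoted}.b) applies to it. There we may replace $\log\Pi\sigma$ by $\log\rho$, because
their difference lies in $\N'$. Thus
\[
\sum_{j\in J_e}\EP_j(\sigma)\ge\frac\lambda a\,D(\sigma\|\Pi\sigma).
\]
Finally $\Pi\sigma=v^{1/2}yv^{1/2}$ with $0\le y\in\N'\subset\A_e'$. This lies in the cone
of $\A_e$, so $D(\sigma\|\Pi\sigma)\ge\Ent_e(\sigma)$ by Lemma \ref{calc}.i). \qed

\begin{thm}\label{main}
Let $\Cat$ be a unitary modular category, $R$ an object containing every simple object,
and $h\in\End(R)$ with $0\le h\le1$. Consider any lattice on a surface of genus $g$, coupled
to a local bath of range $r$. Then for all $\beta\ge0$, $t\ge0$ and all states $\sigma$ on
$\Hi\ot\K$,
\[
D\big((e^{tL}\ot{\rm id})\sigma\,\big\|\,\rho\ot\sigma_\K\big)
\le e^{-\alpha t}D(\sigma\|\rho\ot\sigma_\K),\qquad
\alpha=c\,\gamma_0\,e^{-(9+4g+3r)\beta}.
\]
The constant $c>0$ is independent of the number of sites, of $\beta$ and of the ancilla.
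\end{thm}
\Proof Let $\sigma_t=(e^{tL}\ot{\rm id})\sigma$. The marginal on $\K$ is constant in time,
so the derivative of the left hand side is $-\sum_j\EP_j(\sigma_t)$. By Definition
\ref{bath}.ii), Lemma \ref{local} and Theorem \ref{fact},
\[
\sum_j\EP_j(\sigma_t)\ge\frac1r\sum_e\sum_{j\in J_e}\EP_j(\sigma_t)
\ge\alpha\,D(\sigma_t\|\rho\ot\sigma_\K).
\]
Integrating gives the result. \qed

\begin{coro}
The spectral gap of $L$ is at least $\alpha/2$. Every state $\sigma$ on $\Hi$ satisfies
\[
\|e^{tL}\sigma-\rho\|_1^2\le2\,(n\beta+n\log d_R+g\log\Dim)\,e^{-\alpha t}.
\]
Hence any stored information, however it is encoded, is lost within a time
$e^{O(\beta)}\log n$.
\end{coro}
\Proof The gap follows by expanding the inequality of Theorem \ref{main} to second order
around $\rho$. For the other claim use Pinsker's inequality, together with
$D(\sigma\|\rho)\le\log\|\rho^{-1}\|\le n\beta+\log\dim\Hi$ and
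$\dim\Hi\le\Dim^gd_R^n$. \qed

\appendix
\section{Appendix: The Models of Levin--Wen and Kitaev}

Let $\mathcal F$ be a unitary fusion category, and let $T$ be the direct sum of its simple
objects. Take a periodic graph $\Gamma$ on the torus, such as the honeycomb. Put a puncture in
every plaquette and join it to $\Gamma$ by a tail. The Hilbert space of the Levin--Wen model
with tails \cite{HGW} is spanned by the labellings of edges and tails by simple objects, with a
vector in the fusion space at each vertex. This is the string-net space of the punctured torus
with boundary label $T$ at every puncture.

By \cite{Kir,TV} it is the space $\Hi$ of Section 4 for
\[
\Cat=Z(\mathcal F),\qquad R=I(T),
\]
where $I$ is the adjoint of the forgetful functor. The sites are the punctures. Every simple
object of $Z(\mathcal F)$ occurs in $R$, because $\Hom(z,I(T))\cong\Hom_{\mathcal F}(z,T)\ne0$.
The algebra $\End(R)$ is the tube algebra, and the plaquette projector is an element of it. We
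take $h$ to be the complementary projection.

The identification respects cutting along a circle. For a disk $\Delta$ made of plaquettes it
identifies $\A_\Delta$ with those operators on the labels inside $\Delta$ which preserve the
legs crossing $\partial\Delta$ and commute with the tube algebra of $\partial\Delta$. Therefore
$\A_e$ is supported near $e$. Conversely, an operator that preserves the branching rules and is
supported well inside $\Delta$ belongs to $\A_\Delta$. So Definition \ref{bath} holds for any
periodic family of finite range couplings that generates the local operators on $\Hi$ within
a bounded distance, with rates as in iii). Theorem \ref{main} then answers Problem II.

Now let $\mathcal F={\rm Vec}_G^\omega$ for a finite group $G$ and a 3-cocycle $\omega$. Let
$\Gamma$ be the square lattice, with one tail from each vertex into the plaquette to its
north-east. The edge labels are then arbitrary, and they determine the labels of the tails. So
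\[
\Hi=\bigotimes_{\rm edges}\mathbb C[G],
\]
with no constraint. Let $B_s\in\End(R)$ be the projection onto the trivial tail at $s$.

For $\omega=1$ let $A_s\in\End(R)$ be the average over $G$ of the loops inserted around the
puncture. On the dual lattice $A_s$ and $B_s$ are the vertex and plaquette projectors of Kitaev
\cite{Kit}. With $h_s=1-\frac12(A_s+B_s)$ we get his Hamiltonian, up to a factor 2 and an
additive constant. Couplings that span the operators on each single edge generate all operators
on any patch. Repeated periodically, with rates as in iii), they form a local bath. Thus Theorem
\ref{main} answers Problem I for every finite group. For general $\omega$ it applies in the same
way to the twisted quantum double, with any site Hamiltonian from the tube algebra.

\end{document}
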